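\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Co}{Co}

\title{Goldbach and prime pairs in $\F_q[T]$ for every odd $q>900$}
\author{Claude}
\date{Autonomous unpublished manuscript}

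\begin{document}
\begin{abstract}
Gou, Wang and Xu recently proved the Hardy--Littlewood asymptotics for the Goldbach and prime-pair problems in $\F_q[T]$ for fixed odd $q>10^{200}$. We prove both asymptotics, with the same uniformity and a power saving, for every odd prime power $q>900$. The main new ingredient bounds the Betti numbers attached to a two-point M\"obius sum in the degrees just above the known vanishing range.
\end{abstract}
\maketitle

\section{Introduction}

The Goldbach Conjecture and the Twin Prime Conjecture, two of the four problems posed by Landau in 1912, have exact counterparts in $\F_q[T]$. So do the asymptotic formulas predicted for them by Hardy and Littlewood. The limit $q\to\infty$ in fixed degree is well understood; see for instance \cite{BS}. For fixed $q>2$, constructions of Hall and Pollack \cite{Hall,Pollack} give infinitely many prime pairs with a constant difference, but no asymptotic formula.

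The first asymptotic formulas for fixed $q$ are due to Sawin and Shusterman \cite{SS}. They require $q>685090p^2$, where $p$ is the (odd) characteristic. This excludes $q=p$ and $q=p^2$, and the smallest admissible $q$ is $3^{15}$. Gou, Wang and Xu \cite[Theorems 1.5 and 1.6]{GWX} removed the dependence on $p$ and treated all odd $q>10^{200}$. In characteristic two, the Goldbach Conjecture in large degree over $\F_2$ has been announced in \cite{OG}. In the present paper we lower the threshold in odd characteristic to $900$.

\subsection{Main results}
Let $\cM_n$ be the set of monic polynomials of degree $n$. For $D\ne0$ put
\[
 \mathfrak S_q(D)=\prod_{P\mid D}(1-|P|^{-1})^{-1}\prod_{P\nmid D}\Bigl(1-\frac1{(|P|-1)^2}\Bigr),
\]
where $P$ runs over monic primes and $|P|=q^{\deg P}$. Our error terms involve
\[
 \vartheta_q=\min\{0.9995\,q,\ 6q^{7/8}\}.
\]

\begin{theorem}[Polynomial Goldbach]\label{thm:G}
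Let $q>900$ be an odd prime power. For every monic $N$ of degree $d\ge3$,
\[
 \sum_{F\in\cM_{d-1}}\Lambda(F)\Lambda(N-F)=q^{d-1}\mathfrak S_q(N)+O_q(\vartheta_q^{\,d}).
\]
\end{theorem}

\begin{theorem}[Polynomial prime pairs]\label{thm:T}
Let $q>900$ be an odd prime power. For every $n\ge1$ and every nonzero $h\in\F_q[T]$ with $\deg h<n$,
\[
 \sum_{F\in\cM_n}\Lambda(F)\Lambda(F+h)=q^n\mathfrak S_q(h)+O_q(\vartheta_q^{\,n}).
\]
\end{theorem}

Over these fields, therefore, every monic polynomial of large degree is a sum of two monic primes, and every nonzero polynomial is a difference of two monic primes infinitely often. For $q>10^{200}$ the error term is also smaller than the $O_q(q^{23n/24})$ of \cite{GWX}.

\subsection{Proof sketch}
Expanding both von Mangoldt functions leads to sums of $\mu(C)\mu(Z)$ over the solutions of $QZ\pm BC=D$, as in \cite{SS,GWX}. We treat $C$ and $Z$ symmetrically. If one of them has degree at most $0.614n$, we use it as a modulus and estimate a factorization function in a squarefree progression, following Sawin \cite{Sawin}. The Goldbach problem also prescribes a subleading coefficient, and Section~\ref{sec:AP} extends Sawin's argument to cover this.

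Otherwise we fix $B$ and $Q$. What remains is a two-point M\"obius sum over an affine space of dimension $L\ge0.228n-1$. It is at most $\sum_\alpha h^\alpha q^{L-\alpha/2}$, where the $h^\alpha$ are the Betti numbers of a quadratic local system on a discriminant complement. In \cite{GWX} it is shown that $h^\alpha=0$ for $\alpha<L/2-O(1)$ and that $\sum h^\alpha\le10^{O(n)}$. We bound each $h^\alpha$ separately, in two ways. Up to polynomial factors,
\[
 h^\alpha\ll2^\alpha\binom{n+L}{\alpha},\qquad
 h^\alpha\ll20^{2\alpha-L}\,1.131^n\,1.117^L,
\]
where the second bound requires $\alpha\le(1-1/p)L-3$. The first comes from an exact Euler characteristic in characteristic zero. For the second we continue the sieve of \cite{GWX} past the range in which it gives vanishing. Each remaining term is cut out by only about $2\alpha-L$ conditions on the positions of the double roots, and so has little cohomology in the relevant degree. Thus the groups that may carry the largest Frobenius eigenvalues are the smallest ones.

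Several ingredients are borrowed. The deformation from discriminants to resultants is from \cite{GWX}. The reduction modulo $2$ is from \cite{ACD}, and our sieve is an elementary case of the inclusion--exclusion of Das and Howe \cite{DH}. The method of bounding Betti numbers by hyperplane sections and specialization is that of Wan and Zhang \cite{WZ}. For Euler characteristics of general linear sections, see \cite{DP,Aluffi}.

\subsection{Further remarks}
Both asymptotic formulas are expected to hold for every $q$. We do not prove this. Our argument says nothing about even $q$ or about odd $q<900$. The threshold is set by the terms with $\deg C\approx\deg Z\approx0.614n$, where both of our estimates are barely nontrivial.

\subsection*{Notation}
Throughout, $q$ is a power of an odd prime $p$, and $\kk=\overline{\F}_q$. We write $\varphi(g)=\#(\F_q[T]/g)^\times$, and $\tr f$ for the sum of the roots of a monic $f$. Cohomology is geometric, with coefficients in $\F_2$ or a $2$-adic field, and Tate twists are omitted. Dimensions are denoted by $h^i$ and $h^i_c$.

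Let $\cO$ be the ring of Witt vectors of $\kk$, with a fixed embedding in $\CC$. Its residue classes are infinite, so any tuple in $\kk$ lifts to a tuple in $\cO$ avoiding a prescribed complex hypersurface. We call this a \emph{general lift}.

\section{Betti numbers from Euler characteristics}

\subsection{Hyperplane sections and specialization}
The next lemma combines Deligne's weak Lefschetz theorem \cite[Appendix]{Katz} with the specialization principle of \cite{WZ}. We recall the proof because we also need coefficients in $\F_2$.

\begin{lemma}\label{lem:tools}\leavevmode
\begin{enumerate}[\upshape(i)]
\item Let $f\colon Y\to\A^N$ be quasi-finite over $\kk$, with $\dim Y\le e$, and let $\cF$ be a constructible sheaf. For $0\le s\le e$, let $Y_s$ be the preimage of a general affine subspace of codimension $e-s$. Then $h_c^{2e-s}(Y,\cF)\le h_c^s(Y_s,\cF)$.
\item Let $\cF$ be lisse on a smooth affine $\cO$-scheme of relative dimension $N+s$, and let $\mathcal Y$ be cut out in this scheme by $N$ equations. Then $H_c^i(\mathcal Y_\kk,\cF)=0$ for $i<s$, and $h_c^s(\mathcal Y_\kk,\cF)\le h_c^s(\mathcal Y_\CC,\cF)$.
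\item Let $Y$ be smooth and affine of pure dimension $s$ over $\CC$, let $f\colon Y\to\A^N$ be quasi-finite, and let $\cF$ be lisse. If $Y'$ is the preimage of a general hyperplane, then $h_c^s(Y,\cF)\le|\chi(Y,\cF)-\chi(Y',\cF)|$.
\end{enumerate}
If $\cF=\Q_2$ and a product of symmetric groups acts, leaving $f$ invariant, the same statements hold for each isotypic part.
\end{lemma}

\begin{proof}
Let $P$ be the extension by zero of $f_!\cF[e]$ to $\PP^N$. It lies in ${}^pD^{\le0}$, so Artin's theorem gives $H^i(\PP^N\setminus H,P)=0$ for $i>0$ and any hyperplane $\iota\colon H\to\PP^N$. For general $H$, generic base change gives $\iota^!P=\iota^*P[-2]$. Hence the Gysin map $H_c^{i-2}(f^{-1}H,\cF)\to H_c^i(Y,\cF)$ is surjective for $i>e$ and bijective for $i>e+1$. Iterating proves (i).

In the setting of (iii), the dual statement is that $H^i(Y,Y';\cF^\vee)=0$ for $i<s$. These groups also vanish for $i>s$, since $Y$ and $Y'$ are affine. So $H^s(Y,Y';\cF^\vee)$ has the stated dimension, and it surjects onto $H^s(Y,\cF^\vee)$.

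For (ii), Gabber's affine Lefschetz theorem \cite{PS} and duality show that compactly supported direct images by affine morphisms of finite-type $\cO$-schemes preserve ${}^pD^{\ge0}$. Applying this to the complement of each equation in turn gives $\cF[s+1]\in{}^pD^{\ge0}(\mathcal Y)$. Now apply it to $\mathcal Y\to\operatorname{Spec}\cO$. The direct images of $\cF$ vanish in degrees below $s$, and the one in degree $s$ has no sections supported at the closed point. Its specialization map is therefore injective.

All the maps used are equivariant, which proves the last assertion.
\end{proof}

\subsection{Linear sections of symmetric powers}
We compute Euler characteristics over $\CC$ by the logarithmic Gauss--Bonnet formula. If $\overline X$ is a simple normal crossings compactification of $X$, and $H_1,\dots,H_j$ are general members of base-point-free linear systems on it, then
\begin{equation}\label{eq:GB}
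 \chi(X\cap H_1\cap\dots\cap H_j)=\int_{\overline X}c\bigl(T_{\overline X}(-\log)\bigr)\prod_{i=1}^j\frac{H_i}{1+H_i}.
\end{equation}

Let $\ell=z+k$, and let $\rho$ be the character $\mathrm{sgn}\boxtimes1$ of $S_z\times S_k$. View $\PP^\ell$ as the space of binary forms of degree $\ell$. For $A\subset\PP^\ell$, let $\chi_\rho(A)$ be the Euler characteristic of the $\rho$-part of the compactly supported cohomology of the preimage of $A$ in $(\PP^1)^\ell$.

\begin{lemma}\label{lem:euler}
Fix $\nu\ge0$ distinct points of $\PP^1(\CC)$, and put $\nu'=\max(\nu-1,0)$. Let $A$ consist of the forms that lie in $j$ general hyperplanes and whose values at the $\nu$ points are nonzero and have prescribed general ratios. Then
\[
 \chi_\rho(A)=[u^zv^k]\ \Bigl(\frac{1+u}{1-v}\Bigr)^{2-\nu}\delta^{\nu'}\Bigl(\frac{u+v}{1+2u-uv}\Bigr)^j,
 \qquad \delta=\frac{u+v}{(1+u)(1-v)}.
\]
\end{lemma}

\begin{proof}
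The alternating trace of a permutation is the Euler characteristic of its fixed locus. If the cycle lengths are $m_1,\dots,m_r$, this locus lies in $(\PP^1)^r$, where the hyperplane class is $H=\sum m_ih_i$. Here $h_i$ is the class of a point in the $i$th factor.

The ratios are prescribed by $\nu'$ equations of class $H$. If $\nu\ge1$, then a solution at which one of the $\nu$ values vanishes has all of them vanishing, which happens in codimension $\nu'+1$. So the closure of a general fiber of the ratio map has class $H^{\nu'}$.

Consider the boundary divisor on which some coordinate is one of the $\nu$ points. After blowing up its strata, the ratio map extends to a morphism to $(\PP^1)^{\nu'}$. The new logarithmic tangent bundle is the pullback of the old one. A general fiber is transverse to the boundary and has trivial normal bundle. By \eqref{eq:GB}, the trace is
\[
 \int_{(\PP^1)^r}\Phi(H)\prod_i\bigl(1+(2-\nu)h_i\bigr),\qquad \Phi(H)=H^{\nu'}\Bigl(\frac H{1+H}\Bigr)^j.
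\]
For $\Phi(H)=e^{tH}$ this integral would be $\prod_i(2-\nu+m_it)$. Averaging that against $\rho$ and summing with weight $u^zv^k$ gives
\[
 \exp\sum_{m\ge1}\frac{(v^m-(-u)^m)(2-\nu+mt)}m=\Bigl(\frac{1+u}{1-v}\Bigr)^{2-\nu}e^{t\delta}.
\]
Comparing powers of $t$, we may replace $e^{t\delta}$ by $\Phi(\delta)$ for any power series $\Phi$. Finally, $\delta/(1+\delta)=(u+v)/(1+2u-uv)$.
\end{proof}

\subsection{Discriminant complements}
Let $z_1,z_2\ge3$ and $\Delta=z_1+z_2+2$. Let $\Omega\subset\A^\Delta$ be the space of pairs of binary forms of degrees $z_1,z_2$ with nonzero discriminants. Let $\cL$ be the rank-one $\Q_2$-local system on $\Omega$ defined by the square root of the product of the discriminants. Over $\CC$, let $\Omega_t$ be the section of $\Omega$ by a general affine subspace of dimension $t$. Put $\pi_t=\chi(\Omega_t)-\chi(\Omega_{t-1})$, with $\Omega_{-1}$ empty.

\begin{lemma}\label{lem:polar}
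We have $\sum_{t=0}^\Delta\pi_tw^t=(1-w)^8(1-2w)^{\Delta-8}$. In particular $|\pi_t|\le2^t\binom\Delta t$.
\end{lemma}

\begin{proof}
First consider forms of a single degree $z\ge3$, and apply Lemma~\ref{lem:euler} with $\nu=k=0$. The squarefree forms in a general $\PP^t\setminus\PP^{t-1}\subset\PP^z$ have Euler characteristic
\begin{equation}\label{eq:one}
 [u^t]\,(1+u)^3(1+2u)^{t-z-1}=[w^t]\,(1-w)^3(1-2w)^{z-3},
\end{equation}
by the substitution $w=u/(1+2u)$.

The projectivization $\PP\Omega$ is a $\mathbb G_m$-bundle over the product of the two spaces of squarefree forms. Compactify it by a $\PP^1$-bundle over a product of normal crossings compactifications. The relative logarithmic tangent bundle is trivial. If $H,H_1,H_2$ are the three hyperplane classes, then $\Phi(H)$ pushes forward to $(\Phi(H_1)-\Phi(H_2))/(H_1-H_2)$. With $\omega_i=H_i/(1+H_i)$, the class $(H/(1+H))^j$ therefore pushes forward to
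\[
 \sum_{j_1+j_2=j-1}(1-\omega_1)\omega_1^{j_1}\,(1-\omega_2)\omega_2^{j_2}.
\]
By \eqref{eq:GB} and \eqref{eq:one}, a general $\PP^t$ meets $\PP\Omega$ in a set of Euler characteristic $[w^t](1-w)^6(1-2w)^{\Delta-8}$. For $t<\Delta$, the section $\Omega_t$ projects isomorphically onto $\PP\Omega\cap(\PP^t\setminus\PP^{t-1})$. Also $\chi(\Omega)=0$. Taking differences twice proves the formula.
\end{proof}

\begin{proposition}\label{prop:betti}
Let $j\le\Delta$, and let $M\subset\A^j_\kk$ be the preimage of $\Omega$ under an affine-linear map.
\begin{enumerate}[\upshape(i)]
\item For $s\ge0$ we have $h_c^{2j-s}(M,\cL)\le2^s\binom\Delta s$.
\item Let $0\le d\le N$. Let $Y\subset M\times\A^{N-d}$ be cut out by $N$ equations, each of degree at most two on $\A^j$ and at most one on $\A^{N-d}$. Suppose that $Y\to M$ is quasi-finite and $\dim Y\le j-d$. Then for $s\ge0$, with an absolute implied constant,
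\[
 h_c^{2(j-d)-s}(Y,\F_2)\ll20^{d+2s}\,1.005^\Delta\,1.1106^N.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Cohomology with compact supports vanishes below the middle degree by Lemma~\ref{lem:tools}(ii). So we may assume $s\le j$ in (i) and $s\le j-d$ in (ii).

For (i), restrict to a general affine subspace of dimension $s$ and take a general lift of the affine-linear map. The three parts of Lemma~\ref{lem:tools} bound the Betti number by $|\pi_s|$.

For (ii), restrict to a general affine subspace of $\A^j$ of dimension $t=d+s$. Take general lifts of the affine-linear map and of the equations. We obtain a general complete intersection $Y_N\subset\Omega_t\times\A^{N-d}$ of $N$ hypersurfaces of bidegree $(2,1)$. Let $Y_{N+1}$ be its section by one more such hypersurface. Lemma~\ref{lem:tools} bounds our Betti number by $|\chi(Y_N)|+|\chi(Y_{N+1})|$.

If $\Omega_t$ is replaced by $\A^t$, then by \eqref{eq:GB} the Euler characteristic of $Y_N$ becomes
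\begin{align*}
 E(t)&=[x^{N-d}y^t]\,(1+x)^{N-d}(1+y)^t\Bigl(\frac{x+2y}{1+x+2y}\Bigr)^N\\
 &=\pm[\xi^{N-d}\zeta^t]\,\frac1{(1+\xi)(1+\zeta)}\Bigl(\frac{\xi+2\zeta+3\xi\zeta}{1-\zeta-2\xi\zeta}\Bigr)^N,
\end{align*}
where $x=-\xi/(1+\xi)$ and $y=-\zeta/(1+\zeta)$. Cauchy's estimate on $|\xi|=1/20$, $|\zeta|=1/400$ gives $E(t)\ll20^{2t-d}\,1.1106^N$, since $1.1075/0.99725<1.1106$.

Now take a normal crossings compactification of $\Omega_t$ mapping to $\PP^t$. By \eqref{eq:GB}, $\chi(Y_N)$ depends linearly on the pushforward to $\PP^t$ of its logarithmic Chern class. This class is determined by the Euler characteristics of the general linear sections. So it equals the corresponding class for the formal sum of affine subspaces $\sum_i\pi_i[\A^{t-i}]$. Hence
\[
 \chi(Y_N)=\sum_{i\le t}\pi_iE(t-i)\ll20^{d+2s}\,1.1106^N\,(1+2/400)^\Delta .
\]
The same calculation with $(N+1,d+1)$ in place of $(N,d)$ bounds $\chi(Y_{N+1})$.
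\end{proof}

\section{Progressions with a prescribed subleading coefficient}\label{sec:AP}

Let $g\in\cM_c$ be squarefree, and let $\ell=z+k>c$. For $a\in(\F_q[T]/g)^\times$ and $\beta\in\F_q$, put
\[
 S(a,\beta)=\sum_{\substack{Z\in\cM_z,\ Q\in\cM_k\\QZ\equiv a\bmod g,\ \tr(QZ)=\beta}}\mu(Z).
\]
Without the condition on the trace, the next estimate follows from \cite[Theorem 1.7]{Sawin}. The compactification argument in Step~2 is Sawin's.

\begin{proposition}\label{prop:AP}
For $0<\tau\le\sqrt5-2$,
\[
 S(a,\beta)=\frac1{q\varphi(g)}\sum_{\substack{Z\in\cM_z,\ Q\in\cM_k\\(QZ,g)=1}}\mu(Z)
 +O_{q,\tau}\biggl(\ell\Bigl(\frac2{(1-\tau)^2}\Bigr)^c\Bigl(\frac{\sqrt q}\tau\Bigr)^{\ell-c}\biggr).
\]
\end{proposition}

\begin{proof}
Put $e=\ell-c$ and $G_x=\prod_{i=1}^\ell(T-x_i)$. The letter $y$ will denote a root of $g$.

\emph{Step 1: Betti numbers.}
Let $Y\subset\A^\ell$ be defined by $\sum x_i=\beta$ and $G_x(y)=a(y)$ for all $y$. It is a complete intersection of dimension $e-1$, finite over the space of coefficients of $G_x$. As in \cite[Lemma 2.1]{Sawin}, $(-1)^zS(a,\beta)$ is the alternating trace of Frobenius on the $\rho$-part of $H_c^*(Y,\Q_2)$.

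Cut $Y$ by $j$ general hyperplanes in the coefficients of $G_x$. Lift the roots $y$ to $\cO$, and take general lifts of the $a(y)$, of $\beta$ and of the hyperplanes. Lift the left side of $\sum x_i=\beta$ to
\[
 p^{-1}\Bigl(1-\prod_i(1-px_i)\Bigr).
\]
Over $\CC$ the lifted equation prescribes $G_x(1/p)$. Thus Lemma~\ref{lem:euler} applies, with the $\nu=c+2$ points consisting of $\infty$, $1/p$ and the lifted roots. The Euler characteristic is
\[
 [u^zv^k]\ \delta\,\Bigl(\frac{u+v}{(1+u)^2}\Bigr)^c\Bigl(\frac{u+v}{1+2u-uv}\Bigr)^j.
\]
On $|u|=|v|=\tau$ the last factor has modulus at most one, because $2\tau\le1-2\tau-\tau^2$. By Cauchy's estimate and Lemma~\ref{lem:tools}, the $\rho$-part of $H_c^*(Y,\Q_2)$ has total dimension
\begin{equation}\label{eq:APbetti}
 \ll_\tau\ell\,\bigl(2/(1-\tau)^2\bigr)^c\,\tau^{-e}.
\end{equation}

\emph{Step 2: Variation of the residue class.}
In this step and the next, implied constants may depend on $q$, $g$ and $\ell$. Let $\F$ be a finite extension of $\F_q$ and let $\psi$ be an additive character of $\F$. Define $S_\F(a,\beta)$ as above over $\F$, and put $S^\psi(a)=\sum_\beta\psi(\beta)S_\F(a,\beta)$.

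Let $\mathbb T$ be the torus of units modulo $g$. Regard $G_x$ as a binary form, and define $\overline Y\subset(\PP^1)^\ell\times\mathbb T$ by $G_x(y)=a(y)G_x(\infty)$ for all $y$. Let $K$ be the extension by zero of the Artin--Schreier sheaf $\cL_\psi(\sum x_i)$ from the open set $G_x(\infty)\ne0$. Then $(-1)^zS^\psi$ is the trace function of the $\rho$-part of the direct image of $K$ under the proper map $\overline Y\to\mathbb T$. The fibers have dimension $e$.

At a boundary point, $G_x$ vanishes at $\infty$ and at every $y$. Let $I_y$ and $I_\infty$ index the coordinates equal to $y$ and to $\infty$. The local equations are
\[
 \epsilon_y(x,a)\prod_{i\in I_y}(y-x_i)=\prod_{i\in I_\infty}x_i^{-1},
\]
with units $\epsilon_y$. For each $y$, choose one $i\in I_y$ and replace the coordinate $x_i$ by $\epsilon_y(x,a)(y-x_i)$. This is an \'etale change of coordinates over $\mathbb T$, and it removes $a$ from the equations. The coordinates in $I_\infty$ are unchanged, and the factors $\cL_\psi(x_i)$ with $i\notin I_\infty$ are \'etale locally trivial. So near the boundary, $(\overline Y,K)$ is \'etale locally a constant family, and hence universally locally acyclic.

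Away from the boundary the Jacobian is a Cauchy matrix, up to scaling its rows. The map is therefore smooth wherever the $x_i$ take at least $c$ distinct values. In a fiber, the set where they take fewer values is closed and misses the boundary. It is complete and affine, hence finite. So along any trait in $\mathbb T$, the vanishing cycles have finite support and lie in degrees at most $e$. It follows that the direct images of $K$ in degrees $i\ge e+2$ are lisse.

\emph{Step 3: Weights.}
By Step~2 and Deligne's theorem \cite{Deligne}, $S^\psi(a)-S^\psi(a')$ is the trace function of a virtual lisse mixed sheaf on $\mathbb T^2$, up to $O(|\F|^{(e+1)/2})$. All ranks are bounded independently of $\psi$, by constructibility. Expanding in characters modulo $g$ and using Weil's Riemann Hypothesis shows that this difference has mean square $O(|\F|^e)$. The same holds over every extension of $\F$.

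The irreducible constituents of the virtual sheaf are pure. If one of weight greater than $e+1$ survived cancellation, orthogonality of the trace functions of largest weight would contradict the mean square bound. Hence
\[
 S^\psi(a)-S^\psi(a')\ll|\F|^{(e+1)/2}\qquad\text{for all }a,a'.
\]
For $\psi\ne1$, the mean of $S^\psi$ is $O(|\F|^{\ell/2-c})$, again by Weil. Fourier inversion in $\beta$ now gives
\[
 S_\F(a,\beta)-S_\F(a',\beta')\ll|\F|^{(e+1)/2}.
\]

Take $a,a',\beta,\beta'$ defined over $\F_q$ and let $\F$ vary. Every Frobenius eigenvalue that survives cancellation in this difference must have modulus at most $q^{(e+1)/2}$. The number of eigenvalues is bounded by \eqref{eq:APbetti}. So $S(a,\beta)-S(a',\beta')$ is bounded by the error term of the proposition, with a constant depending only on $q$ and $\tau$. Averaging over $a'$ and $\beta'$ completes the proof.
\end{proof}

\section{M\"obius correlations on affine families}

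A \emph{primitive family} of length $L$ and size $m$ is a pair $f_i=a_iw+b_i$ ($i=1,2$), with $w$ running over the polynomials of degree less than $L$, such that
\begin{equation}\label{eq:family}
\begin{gathered}
 a_i\ne0,\qquad(a_i,b_i)=1,\qquad b_i\text{ is monic of degree }n_i\ge\deg a_i+L,\\
 D:=a_1b_2-a_2b_1\ne0,\qquad\deg D\le m,\qquad n_1+n_2\le m+L.
\end{gathered}
\end{equation}
Then $L\le m$, the polynomial $a_i$ is nonzero at each root of $f_i$, and every common root of $f_1$ and $f_2$ is a root of $D$.

Let $U\subset\A^L$ be the set where $f_1$ and $f_2$ are both squarefree. For $L\ge3$, Proposition~\ref{prop:betti}(i) and Poincar\'e duality give
\begin{equation}\label{eq:first}
 h^\alpha(U,\cL)\le2^\alpha\binom{m+L+2}\alpha.
\end{equation}
For $\alpha$ near $L/2$ we can do better.

\begin{proposition}\label{prop:second}
Let $0\le\alpha\le(1-1/p)L-3$. If $2\alpha<L-1$, then $H^\alpha(U,\cL)=0$. In all cases, with an absolute implied constant,
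\[
 h^\alpha(U,\cL)\ll L^2\,20^{2\alpha-L}\,1.131^m\,1.117^L.
\]
\end{proposition}

The vanishing assertion is essentially that of \cite[\S7]{GWX}. We prove the proposition in the next three subsections, working over $\kk$.

\subsection{Deformation and sieve}
Put $r=n_1+n_2$, $V=\kk[T]_{<r}$, $X=\A^L\times V$ and $X_0=\A^L\times\{0\}$. For $v\in V$ let $g_i=f_i'+a_iv$, where the prime denotes differentiation in $T$. Let $W\subset X$ be the set where $\Res(f_1,g_1)\Res(f_2,g_2)\ne0$. The square root of this function extends $\cL$ from $U=W\cap X_0$ to $W$.

Fix $w$, and suppose that $f_1$ has a root $x$ of odd multiplicity with $D(x)\ne0$. The values of $v$ at the distinct roots of $f_1f_2$ are independent coordinates. The coordinate $g_1(x)$ splits off from the fiber of $W$ a factor $\mathbb G_m$ carrying a nontrivial Kummer sheaf, so the fiber has no compactly supported cohomology.

For every other $w$ we have $f_1=eh^2$ with $e\mid\rad D$. A tangent vector to this locus satisfies $a_1\dot w=2eh\dot h$, so $eh\mid\dot w$. Since $\deg(eh)\ge L/2$, the locus has dimension at most $L/2$. Hence $H_c^i(W,\cL)=0$ for $i>2r+L$, and so $H^\alpha(W,\cL)=0$ for $\alpha<L$. The sheaf $\cL$ has a $\Z_2$-lattice that is constant modulo $2$. Therefore
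\begin{equation}\label{eq:relative}
 h^\alpha(U,\cL)\le h^{\alpha+1}(W,U;\cL)\le h^{\alpha+1}(W,U;\F_2).
\end{equation}

For the rest of the proof, coefficients are in $\F_2$. Tensoring a complex $K$ on $X$ with the cone of the Gysin map of $X_0$, and taking cohomology with compact supports, defines a cohomological functor $\Co^i(K)$ with an exact sequence
\[
 H_c^i(X_0,K)\to H_c^{i+2r}(X,K)\to\Co^i(K)\to H_c^{i+1}(X_0,K).
\]
Let $\cK$ be the extension by zero of $\F_2$ from $W$. By duality, the right side of \eqref{eq:relative} equals $\dim\Co^{2L-\alpha-1}(\cK)$.

Let $\varpi\colon Z\to X$ be the disjoint union of the two finite $X$-schemes $\{f_i(x)=g_i(x)=0\}$. Put $\cK^J=\bigwedge^J\varpi_*\F_2$, with differential given by exterior multiplication by the section $1$. Checking stalks shows that $\cK^\bullet$ is a resolution of $\cK$. Symmetrization identifies $\cK^J$ with the sheaf of symmetric functions on the $J$-fold fiber power of $Z$ that vanish on the diagonals. So $\cK^J$ is the compactly supported direct image of $\F_2$ from the space $I^J$ of unordered sets of $J$ distinct points in a fiber of $\varpi$. We truncate the resolution to
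\begin{equation}\label{eq:sieve}
 0\to\cK\to\cK^0\to\dots\to\cK^{\alpha+1}\to\mathcal R\to0,\qquad\mathcal R\subset\cK^{\alpha+2}.
\end{equation}

\subsection{The incidence strata}
Let $J\le\alpha+2$. We stratify $I^J$ according to which marked points are roots of $D$. A stratum $I$ is given by monic divisors $e_1,e_2$ of $\rad D$ and integers $j_1,j_2\ge0$. It consists of the tuples $(w,v,u_1,u_2)$ with
\[
 e_iu_i\mid f_i,\qquad e_iu_i\mid g_i,\qquad(u_1,u_2)\in M.
\]
Here $M$ is the set of pairs of monic squarefree polynomials of degrees $j_1,j_2$, both prime to $D$. Put
\[
 j=j_1+j_2,\qquad E=\operatorname{lcm}(e_1,e_2),\qquad\gamma=\deg E,\qquad d=2(j+\gamma)-L.
\]
Then $j+\gamma\le J\le j+2\gamma$, and $R=Eu_1u_2$ is squarefree on $I$. Let $I_0$ be the part of $I$ where $v=0$. It is defined by $(e_iu_i)^2\mid f_i$.

The conditions defining $I$ prescribe $w$ modulo $R$, and then $v$ modulo $R$. At a common root of $e_1$ and $e_2$ we have $a_1g_2-a_2g_1=D'$, so the consistency of the conditions there does not depend on the variables. Hence a nonempty $I$ is an iterated affine bundle over
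\[
 M'=\{(u_1,u_2)\in M:(u_1,u_2)=(u_1,a_1)=(u_2,a_2)=1\},
\]
and
\begin{equation}\label{eq:dimI}
 \dim I=r+L-j-2\gamma.
\end{equation}

If $d\le0$, put $h=R\cdot(v/R'\bmod R)$. Then $\deg h<L$, and $h=0$, $h'=v$ at the roots of $R$. The translation $w\mapsto w+h$ identifies $I$ with $I_0\times V$ over $V$. By the K\"unneth formula, such a stratum contributes nothing to $\Co^*$.

For $d>0$ the dimension of $I_0$ no longer follows from linear algebra.

\begin{lemma}\label{lem:dim}
We have $\dim I_0\le\max\{L-j-2\gamma,\ \lceil L/p\rceil\}$.
\end{lemma}

\begin{proof}
Order the roots $x_1,\dots,x_j$ of $u_1u_2$, and work at a general point of a reduced irreducible component. Let $x$ be a root of $u_i$, and let $t\ge2$ be the order of vanishing of $\phi=w+b_i/a_i$ at $x$. The Hasse derivatives $\phi^{[0]},\dots,\phi^{[t-1]}$ vanish at $x$ along the whole component. Differentiating, a tangent vector satisfies
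\[
 \dot w^{[k]}(x)=0\quad(0\le k\le t-2),\qquad\dot w^{[t-1]}(x)+t\,\phi^{[t]}(x)\,\dot x=0.
\]
It also satisfies $E^2\mid\dot w$. If $p\nmid t$, then $\dot w(x)=0$ and $\dot w$ determines $\dot x$. If $p\mid t$, then $t\ge3$ and $\dot w$ vanishes twice at $x$. So if $\lambda$ of the $j$ roots have $p\mid t$, the dimension is at most
\[
 \max\{L-2\gamma-j-\lambda,0\}+\lambda=\max\{L-2\gamma-j,\lambda\}.
\]
Finally, suppose $\lambda\ge\lceil L/p\rceil$. Then $\lceil L/p\rceil$ of these $\lambda$ roots determine $w$, and $w$ determines all the roots up to finitely many choices. In this case the dimension is at most $\lceil L/p\rceil$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:second}}
The hypothesis on $\alpha$ gives $\lceil L/p\rceil\le L-\alpha-2$. By \eqref{eq:dimI} and Lemma~\ref{lem:dim}, the nonzero stalks of $\mathcal R$ lie in codimension at least $\alpha+2$, both in $X$ and in $X_0$. Hence $\Co^{2L-2\alpha-3}(\mathcal R)=0$. It follows from \eqref{eq:relative} and \eqref{eq:sieve} that
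\begin{equation}\label{eq:strata}
 h^\alpha(U,\cL)\le\sum_I\bigl(h_c^{2L-\alpha-J}(I_0)+h_c^{2r+2L-\alpha-J-1}(I)\bigr),
\end{equation}
where $I$ runs over the strata with $J\le\alpha+1$ and $d>0$.

For such a stratum, define $s$ by $2L-\alpha-J=2(L-j-2\gamma)-s$. Since $J\le j+2\gamma$,
\begin{equation}\label{eq:s}
 s\le\alpha-j-2\gamma,\qquad d+2s\le2\alpha-L-2\gamma.
\end{equation}
The second term in \eqref{eq:strata} is at most $h_c^{2j-s-1}(M')$, which vanishes for $s<-1$. The first vanishes for $s<0$ by Lemma~\ref{lem:dim}, because $2L-\alpha-J>2\lceil L/p\rceil$. A nonzero term therefore requires $2\alpha-L\ge-1$. This proves the vanishing assertion.

We bound the remaining terms by Proposition~\ref{prop:betti}(ii). The set $M$ is defined by the squarefreeness of $u_1\rad D$ and $u_2\rad D$. It is thus a preimage of $\Omega$ with $j\le\Delta\le L+2m+8$. (A monic quadratic is viewed as a cubic form. A polynomial of degree at most one imposes no condition and is replaced by a fixed squarefree cubic.)

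Suppose $s\ge0$ and $I_0\ne\emptyset$. Then $j-d=L-j-2\gamma\ge L-\alpha$, so $\dim I_0\le j-d$ by Lemma~\ref{lem:dim}. The pairs $(f_1,f_2)$ in our family with $e_i^2\mid f_i$ form an affine subspace of codimension $N=r-L+2\gamma\le r$ in the space of monic pairs. Write $f_i=u_i^2t_i$ with $t_i$ monic. The $t_i$ have $r-2j=N-d$ free coefficients in all. So $I_0$ is cut out in $M\times\A^{N-d}$ by $N$ equations of bidegree at most $(2,1)$. The map $I_0\to M$ is injective, since $(u_1,u_2)$ determines $w$ modulo $R^2$ and $2\deg R>L$.

In the same way, $M'$ is isomorphic to the set of $(u_1,u_2,t_1,t_2)$ with $(u_1,u_2)\in M$ and $u_it_i=a_iw+b_i$ for some $w$ of degree less than $j$. This has the form required by Proposition~\ref{prop:betti}(ii), with $r-j$ equations and with $0$ in place of $d$.

Since $r\le m+L$, Proposition~\ref{prop:betti}(ii) and \eqref{eq:s} show that each stratum contributes
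\[
 \ll20^{2\alpha-L-2\gamma}\,1.005^{L+2m}\,1.1106^{m+L}.
\]
There are $O(L^2)$ pairs $(j_1,j_2)$, and $\sum_{e_1,e_2}20^{-2\gamma}\le(1+3/400)^m$. Finally,
\[
 1.1106\cdot1.005^2\cdot1.0075<1.131,\qquad1.1106\cdot1.005<1.117.
\]
This proves the proposition.\qed

\subsection{From Betti numbers to the M\"obius sum}

\begin{proposition}\label{prop:chowla}
For a primitive family over $\F_q$ of length $L$ and size $m$, put $\Sigma=\sum_{\deg w<L}\mu(f_1)\mu(f_2)$.
\begin{enumerate}[\upshape(i)]
\item We have $\Sigma\ll_q3^{m+L}q^{3L/4}$.
\item If $q>900$ and $L\ge0.227m$, then $\Sigma\ll_qq^Le^{-m/1000}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $L\ge18$. By Pellet's formula, the trace formula and \cite{Deligne},
\[
 |\Sigma|\le q^L\sum_{\alpha=0}^Lh^\alpha(U,\cL)\,q^{-\alpha/2}.
\]
The terms with $2\alpha<L-1$ vanish by Proposition~\ref{prop:second}. Part (i) now follows from \eqref{eq:first}.

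In (ii) we have $q\ge907$, so $\log\sqrt q>3.405$. Put $\kappa=0.9$ if $p\ge11$, and $\kappa=2/3$ if $p\le7$. In the second case $q\ge3^7$. In both cases
\[
 \kappa\le1-1/p,\qquad\kappa\log(\sqrt q/10)>0.992.
\]
By \eqref{eq:first}, $h^\alpha\le10^\alpha\,1.2^{m+L+2}$. So each term with $\alpha>\kappa L-3$ is
\[
 \ll_q\exp\bigl(0.1824(m+L)-0.992L\bigr)\le e^{-0.0013m}.
\]
For $(L-1)/2\le\alpha\le\kappa L-3$ we use Proposition~\ref{prop:second}. The function $(2\alpha-L)\log20-3.405\alpha$ increases with $\alpha$, and it is less than $-0.6677L$ at $\alpha=0.9L$. So each of these terms is
\[
 \ll L^2\exp\bigl(0.1232m+0.1107L-0.6677L\bigr)\le L^2e^{-0.003m}.
\]
Summing over $\alpha\le L\le m$ proves (ii).
\end{proof}

\section{Proof of Theorems~\ref{thm:G} and~\ref{thm:T}}

\subsection{Uniform notation}
For Theorem~\ref{thm:G}, put $D=N$, $\sigma=-1$, $n=d-1$ and $m=d$. For Theorem~\ref{thm:T}, put $D=h$, $\sigma=1$ and $m=n$. In both cases $G=D+\sigma F$ lies in $\cM_m$ for every $F\in\cM_n$, and $\deg D\le m$. We may assume that $n$ is large. Implied constants may depend on $q$ and on an arbitrarily small $\varepsilon>0$.

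The terms with $(F,D)\ne1$ contribute $O(n^2)$. Since $\Lambda(F)=-\sum_{C\mid F}\mu(C)\deg C$, the other terms sum to
\begin{equation}\label{eq:expand}
 \sum_{c\le n}\sum_{z\le m}cz\sum_{\substack{QZ-\sigma BC=D\\(BCQZ,D)=1}}\mu(C)\mu(Z),
\end{equation}
where $C\in\cM_c$, $B\in\cM_{n-c}$, $Z\in\cM_z$ and $Q\in\cM_{m-z}$. We estimate this twice, with
\[
 (\theta,\tau)=(0.614,\,0.236)\qquad\text{and}\qquad(\theta,\tau)=(3/4,\,1/7).
\]
Put $\eta=(2/(1-\tau)^2)^\theta(\tau\sqrt q)^{\theta-1}$. For the first choice,
\[
 \log\eta<0.614\cdot1.2316-0.386\,(3.405-1.444)<-0.0007.
\]
For the second, $\eta<4q^{-1/8}$.

We will use the following consequence of Rankin's trick. If $D_1\ne0$ has degree $O(n)$, then the sum of $2^{\omega(E)}$ over monic $E\mid D_1^\infty$ of degree $O(n)$ is $O(q^{\varepsilon n})$. Here $\omega(E)$ is the number of primes dividing $E$.

\subsection{Short divisors and the main term}
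Let $g$ be squarefree and prime to $D$, with $\deg g\le\theta n$, and let $z+k\in\{n,m\}$. We have
\[
 \ind_{(Q,D)=1}=\sum_{E_1\mid(Q,D)}\mu(E_1),\qquad
 \mu(Z)\ind_{(Z,D)=1}=\sum_{E_2\mid(Z,D^\infty)}\mu(Z/E_2).
\]
Apply Proposition~\ref{prop:AP} to $Q/E_1$ and $Z/E_2$. If their degrees sum to at most $\deg g$, then both the sum and its main term are $O(q^{\varepsilon n})$ by the divisor bound. Since $\tau\sqrt q>1$, we obtain
\begin{equation}\label{eq:APD}
 \sum_{\substack{QZ\equiv a\bmod g\\\tr(QZ)=\beta,\ (QZ,D)=1}}\mu(Z)
 =\frac1{q\varphi(g)}\sum_{(QZ,gD)=1}\mu(Z)+O\Bigl(\frac{q^{n+\varepsilon n}\eta^n}{|g|}\Bigr),
\end{equation}
where $Z\in\cM_z$ and $Q\in\cM_k$. Summed over all $g$, the errors are $O(q^{n+2\varepsilon n}\eta^n)$.

First take the terms of \eqref{eq:expand} with $z\le\theta n$. Fix $Z$, and apply \eqref{eq:APD} to the product $BC$, with $g=Z$ and $a=-\sigma D$. Sum over $\beta$, and over $c$ with weight $c$. The sum of $\Lambda(F)$ over $F\in\cM_n$ prime to $ZD$ is $q^n+O(n)$. So these terms contribute
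\[
 -q^n\sum_{z\le\theta n}z\sum_{\substack{Z\in\cM_z\\(Z,D)=1}}\frac{\mu(Z)}{\varphi(Z)}+O(q^{n+\varepsilon n}\eta^n).
\]
The inner sum is the coefficient of $u^z$ in
\[
 A(u)=(1-u)\prod_{P\mid D}\Bigl(1-\frac{u^{\deg P}}{|P|}\Bigr)^{-1}\prod_{P\nmid D}\frac{1-u^{\deg P}/(|P|-1)}{1-u^{\deg P}/|P|}.
\]
This function is holomorphic and $O(q^{\varepsilon n})$ on $|u|\le\sqrt q$, and $-A'(1)=\mathfrak S_q(D)$. The main term above is therefore $q^n\mathfrak S_q(D)+O(q^{3n/4})$.

Next take the terms with $c\le\theta n<z$. Fix $C$. The polynomial $F=\sigma(QZ-D)$ must be divisible by $C$ and monic of degree $n$. The second condition is automatic if $\sigma=1$, and it prescribes $\tr(QZ)$ if $\sigma=-1$. Apply \eqref{eq:APD} with $g=C$ and $a=D$. The sum of $\mu(Z)$ over $Z\in\cM_z$ prime to $CD$ is $O(q^{\varepsilon n})$, because its generating function is $(1-qu)\prod_{P\mid CD}(1-u^{\deg P})^{-1}$. There are $O(q^{(1-\theta)n})$ choices of $Q$. So these terms contribute $O(q^{n/2}+q^{n+\varepsilon n}\eta^n)$.

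\subsection{Long divisors}
Now let $c,z>\theta n$, and put $L=c+z-m\ge(2\theta-1)n-1$. There are at most $q^{n-L}$ pairs $(B,Q)$ with $(BQ,D)=1$. Fix one for which $QZ-\sigma BC=D$ has a solution $(C_0,Z_0)\in\cM_c\times\cM_z$. Then $(B,Q)=1$, and the solutions are
\[
 f_1=C=Qw+C_0,\qquad f_2=Z=\sigma Bw+Z_0,\qquad\deg w<L.
\]
This is a primitive family of length $L$ and size $m$. We must sum $\mu(f_1)\mu(f_2)$ over it subject to $(f_1f_2,D)=1$. Imposing this condition geometrically would increase the Betti numbers, so we remove it arithmetically.

Let $P$ be a prime. In any primitive family, $P\mid f_1f_2$ on at most two classes $w\equiv w_0\bmod P$. On such a class put $f_i^*=f_i/P$ if $P\mid f_i$, and $f_i^*=f_i$ otherwise. Then
\[
 \mu(f_1)\mu(f_2)\ind_{P\nmid f_1f_2}
 =\mu(f_1)\mu(f_2)+\sum_{w_0}\pm\ind_{w\equiv w_0}\,\mu(f_1^*)\mu(f_2^*)\ind_{P\nmid f_1^*f_2^*},
\]
with signs depending only on $w_0$. If $\deg P\ge L$, a class contains at most one $w$. Otherwise, in the variable $(w-w_0)/P$, the pair $(f_1^*,f_2^*)$ is a primitive family of length $L-\deg P$ and size $m$. Indeed, the sum of the degrees drops by at least $\deg P$, and the determinant in \eqref{eq:family} is unchanged or divided by $P$.

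Iterate this identity for each $P\mid D$. A polynomial that is not divided by $P$ at one step stays prime to $P$ at all later steps. So at most $2^{\omega(E)}$ classes occur for each modulus $E\mid D^\infty$. Up to $O(q^{\varepsilon n})$, our sum is thus a signed sum of $O(q^{\varepsilon n})$ unrestricted sums over primitive families of size $m$ and lengths $L'\le L$.

Suppose $\theta=0.614$. If $L'\ge0.227m$, we use Proposition~\ref{prop:chowla}(ii). Otherwise $L-L'\ge0.001n-2$, and the trivial bound $q^{L'}$ is already $O(q^Le^{-n/1000})$. Summing over $B$, $Q$, $c$ and $z$, the long divisors contribute $O(q^{n+\varepsilon n}e^{-n/1000})$.

Suppose $\theta=3/4$. Then $L\ge n/2-1$. By Proposition~\ref{prop:chowla}(i) and $q^{1/4}>3$, the long divisors contribute
\[
 \ll q^{n+\varepsilon n}\,3^m\max_L\,(3q^{-1/4})^L\ll q^{\varepsilon n}\bigl(3^{3/2}q^{7/8}\bigr)^n.
\]

Take $\varepsilon$ small in terms of $q$. Since $e^{-0.0007}<0.9995$, the first choice of $(\theta,\tau)$ shows that \eqref{eq:expand} equals $q^n\mathfrak S_q(D)+O_q((0.9995q)^n)$. Since $3^{3/2}<6$, the second gives the error $O_q((6q^{7/8})^n)$. This proves Theorems~\ref{thm:G} and~\ref{thm:T}.\qed

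\end{document}
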